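\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CM}{\mathcal{C}(M)}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\F}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rb}{\bar r}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{center}
{\Large\bf Many closed hypersurfaces of large constant mean curvature
in every closed Riemannian manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\noindent We prove that, in any closed Riemannian manifold of dimension
between $3$ and $7$, the number of connected, closed, almost embedded
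hypersurfaces which solve
$$
H=c
$$
tends to infinity as $c\to+\infty$. More precisely, for all large $c$ at
least $\gamma c^2$ open sets are bounded by hypersurfaces of mean curvature
$c$, with $\gamma>0$ independent of $c$. No symmetry, nondegeneracy or
nonresonance is assumed. The solutions come from the linking between a family
of unions of small balls and a Nehari-type set, defined by conditions on
disjoint pieces of a set of finite perimeter.

\section{Introduction}

This paper is about the number of closed hypersurfaces $\Sigma=\partial\Omega$
which satisfy
\begin{equation}\label{eq}
H_\Sigma=c\,h\qquad\mbox{on}\ \Sigma,
\end{equation}
when the constant $c$ is large. The setting is as follows. The ambient space
$(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $n+1$,
with $2\le n\le 6$. The mean curvature $H_\Sigma$ is the sum of the principal
curvatures, with the sign for which the boundary of a Euclidean ball of radius
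$r$ has mean curvature $n/r$. The function $h\in C^\infty(M)$ is of one of two
kinds, and to each kind we attach an exponent $\alpha$:
\begin{enumerate}
\item[(a)] $h\equiv1$, and $\alpha=2$.
\item[(b)] $h$ is a Morse function with $\min h=1$, and $\alpha=2(n+1)/(n+3)$.
\end{enumerate}
Case (a), constant mean curvature, is the one of main interest.

As in \cite{ZZ1}, the image of a smooth immersion of a closed $n$-manifold is
called {\em almost embedded}\/ if, near each point where it is not embedded, it
consists of embedded sheets which touch without crossing. We write $\CM$ for
the space of sets of finite perimeter in $M$, modulo null sets, and $P$ for the
perimeter. A {\em solution}\/ of (\ref{eq}) is an open set $\Omega\in\CM$
whose boundary is a nonempty almost embedded hypersurface satisfying
(\ref{eq}) and having multiplicity one. The last requirement means that, up to
an $\Hn$-null set, the hypersurface is embedded and coincides with the reduced
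boundary of $\Omega$.

Solutions are critical points of the energy
$$
\A_c(E)=P(E)-c\int_Eh,\qquad E\in\CM.
$$
Let $\omega$ be the volume of the unit ball of $\R^{n+1}$. For $h\equiv1$, the
energy of a Euclidean ball whose boundary has mean curvature $c$ is
$$
m_c=\omega\,(n/c)^n.
$$
We shall prove

\begin{Thm}\label{thm}
There are positive constants $\gamma$ and $c_0$, depending only on $(M,g)$ and
$h$, with the following property. For every $c>c_0$ and every integer $k$ with
$1\le k\le\gamma c^\alpha$, equation {\rm (\ref{eq})} has a solution
$\Omega_k$ such that
\begin{equation}\label{levels}
k\,m_c<\A_c(\Omega_k)<(k+2)\,m_c,
\end{equation}
and the hypersurfaces $\partial\Omega_k$ are pairwise distinct. Moreover, $M$
contains at least $\log_2\lfloor\gamma c^\alpha\rfloor$ distinct connected,
closed, almost embedded hypersurfaces of mean curvature $c\,h$.
\end{Thm}

In particular, for every metric, the number of connected closed hypersurfaces
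of constant mean curvature $c$ tends to infinity with $c$. The bound $n\le6$ is
used only through the min-max theorem quoted in Section~\ref{section3}. We do
not claim that $\alpha$ is optimal, and the theorem says nothing about the
topology of the solutions. It also leaves open the multiplicity problem for a
fixed, arbitrary value of $c$, including the twin bubble conjecture discussed in
\cite{Z2}.

Theorem~\ref{thm} settles the large $c$ end of the multiplicity problem for
constant mean curvature hypersurfaces. Zhou and Zhu \cite{ZZ1} proved that one
solution exists for each $c>0$, and they treated prescribed mean curvature in
\cite{ZZ2}. Dey \cite{D} proved that the number of solutions is at least a
constant times $c^{-1/(n+1)}$, so that it is unbounded as $c\to0$. His argument
regards $\A_c$ as a small perturbation of the area and does not apply when $c$
is large.

For large $c$, the known solutions come from perturbation methods. Ye \cite{Y}
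found small spheres near nondegenerate critical points of the scalar
curvature. Pacard and Xu \cite{PX} removed the nondegeneracy and obtained at
least as many spheres as the Lusternik--Schnirelmann category of $M$. To our
knowledge, this was the best lower bound valid for every metric and all large
$c$, and it does not grow with $c$. Tubes around closed geodesics and other
minimal submanifolds were constructed in \cite{MP} and \cite{MMP}. These yield
many solutions in favorable cases, but the submanifolds must be nondegenerate
and $c$ must avoid a set of resonant values. Chains of small spheres joined by
necks were constructed in \cite{BM} for axially symmetric metrics.

Our method is adapted from the work of Gir\~ao and Gomes \cite{GG} on multibump
solutions of an indefinite semilinear equation. They split a function into
orthogonal components, impose one Nehari condition on each bump, and require the
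other components to be small. The resulting set is not a manifold. What they
use about it is that a superfluous component costs a definite amount of energy,
and that, by a degree argument, the set cannot be avoided by deforming the
family obtained by scaling the bumps separately. We transfer this scheme to
sets of finite perimeter. The components are the intersections of a set with
$k$ small cubes and with their complement, and the Nehari conditions become
volume conditions.

Two changes are needed. First, no weight holds the bumps in place. So we add
conditions which center each piece in its cube, and we let the balls of the test
family move over all of $M$ and collide. Second, instead of minimizing on the
Nehari-type set, we appeal to a global min-max theorem. For this purpose we fix
the volume of the superfluous component at a positive value. Its energy cost is
then exactly what separates the min-max level from the level of the boundary of
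the test family.

Some other ingredients also have precedents. Maximizing over the positions of
interacting bumps is the basis of \cite{GW}, \cite{LNW} and \cite{CPS}, and
\cite{CPS} combines it with local Nehari and barycenter constraints. The use of
unordered configurations of bubbles with coefficients modulo $2$ goes back to
\cite{BC}. The extra parameter in our test family plays a role like that of the
suspension in \cite{D}. The cutting argument for Lemma~\ref{euclid} is of a
type familiar from the theory of isoperimetric clusters, see \cite{M}.

Section~\ref{section2} introduces the Nehari-type set and contains the energy
estimates. In Section~\ref{section3} we build the test family, prove the
linking, and deduce Theorem~\ref{thm}. The proofs of two technical lemmas are
collected in the Appendix.

\section{A Nehari-type set and energy estimates}\label{section2}

Put $\eps=n/c$ and replace the metric $g$ by $\eps^{-2}g$. From now on,
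distances, geodesic balls $B(x,r)$, volumes $|E|$ and perimeters refer to the
rescaled metric, unless we say otherwise. Then $m_c=\eps^n\omega$ and
$\A_c=\eps^n\A$, where
$$
\A(E)=P(E)-n\int_Eh.
$$
The letter $C$ and the symbol $O(\cdot)$ involve constants which depend only on
$(M,g)$ and $h$, and never on $c$ or $k$. The same applies to the threshold
implicit in the words ``for large $c$''. Euclidean volume and perimeter are
denoted by $|\cdot|_e$ and $P_e$.

We use two standard properties of the perimeter, see \cite[Chapters~12
and~16]{M}. The first is
\begin{equation}\label{submod}
P(E\cup E')+P(E\cap E')\le P(E)+P(E').
\end{equation}
The second concerns cutting $E$ along the level sets of a function $f$, which
for us will be a coordinate or the maximum of the moduli of the coordinates. For
almost every $s$,
\begin{equation}\label{cut}
P(E)=P(E\cap\{f<s\})+P(E\setminus\{f<s\})-2\,\Hn(E\cap\{f=s\}).
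\end{equation}

In $\R^{n+1}$, the isoperimetric inequality
\begin{equation}\label{iso}
P_e(E)\ge(n+1)\,\omega^{1/(n+1)}\,|E|_e^{\,n/(n+1)}
\end{equation}
gives $P_e(E)\ge(n+1)|E|_e$ when $|E|_e\le\omega$. The first lemma extends this
bound to larger sets, provided they are suitably centered. It also fixes the
size of our cubes. Write $Q(s)=(-s,s)^{n+1}$.

\begin{Lem}\label{euclid}
There is $R\ge16$, depending only on $n$, with the following property. Let
$E\subset\R^{n+1}$ be a bounded set of finite perimeter such that
$$
|E\cap Q(R)|_e\le\omega\qquad\mbox{and}\qquad
|E\cap\{\pm y_j>0\}|_e\le{\textstyle\frac{9}{10}}\,\omega
$$
for $j=1,\dots,n+1$ and both signs. Then $P_e(E)\ge(n+1)|E|_e$.
\end{Lem}

The Appendix contains the proof. We now choose the other parameters. Fix
$\beta\in(0,1/3]$ with
\begin{equation}\label{beta}
(n+1)\,\beta^{-1/(n+1)}>n\max h+1.
\end{equation}
The function
$$
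e(r)=(n+1)r^n-nr^{n+1}
$$
attains its maximum $1$ at $r=1$, and vanishes at $0$ and at $(n+1)/n$. Fix
$\rb$ such that
\begin{equation}\label{rbar}
1<\rb<\frac{n+1}{n}\le\frac32\qquad\mbox{and}\qquad e(\rb)\le\frac\beta8.
\end{equation}
Let $\rho=10R\sqrt{n+1}$. For large $c$ the injectivity radius exceeds $\rho$.
In normal coordinates $y$ on any ball of radius $\rho$, the coefficients of the
metric are $\delta_{ij}+O(\eps^2)$, and
\begin{equation}\label{div}
\dv\Big(\sum_jy_j\partial_j\Big)=n+1+O(\eps^2).
\end{equation}
Consequently, for $E$ compactly contained in such a ball,
\begin{equation}\label{compare}
|E|=(1+O(\eps^2))\,|E|_e,\qquad P(E)=(1+O(\eps^2))\,P_e(E).
\end{equation}

Let $\gamma\in(0,1]$ be a constant, to be taken small, and let $k$ be an integer
with $1\le k\le\gamma c^\alpha$. Setting $\tau=\eps^2k^{2/\alpha-1}$, we have
\begin{equation}\label{small}
\eps^2\le\tau\qquad\mbox{and}\qquad k\tau\le n^2\gamma.
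\end{equation}
Let $o$ be a minimum point of $h$. In a normal chart of the original metric
centered at $o$, take $k+1$ points of the lattice $2\rho\eps\,\mathbb{Z}^{n+1}$
as close as possible to the origin, and call them $a_0,a_1,\dots,a_k$. Their
original distance to $o$ is at most $C\eps k^{1/(n+1)}$. This tends to zero as
$c\to+\infty$, uniformly in $k$, because $k\le n^2\eps^{-2}$ and $n\ge2$. So, for
large $c$, their mutual distances in the rescaled metric are at least $\rho$.

For $i=1,\dots,k$, choose normal coordinates $y$ centered at $a_i$. Let $Q_i(s)$
be the subset of $M$ which corresponds to $Q(s)$, and write $Q_i=Q_i(R)$. On
subsets of $Q_i(2R)$, the symbols $y_j$, $|\cdot|_e$ and $P_e$ refer to these
coordinates. The cubes $Q_i(2R)$ have disjoint closures. No ball of radius at
most $\rb$ meets two of them, and $B(a_0,\rb)$ meets none. Furthermore,
\begin{equation}\label{h}
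1\le h\le1+C\tau\qquad\mbox{on each}\ Q_i(2R).
\end{equation}
This is trivial in case (a). In case (b) it holds because $\nabla h(o)=0$ and
$\tau=\eps^2k^{2/(n+1)}$.

\begin{Def}\label{def}
$\N_k$ is the set of all $E\in\CM$ such that, for $i=1,\dots,k$ and
$j=1,\dots,n+1$,
\begin{enumerate}
\item[{\rm (}$\N_i${\rm )}] $|E\cap Q_i|_e-\omega=0$,
\item[{\rm (}$\N_{ii}${\rm )}]
$|E\cap Q_i\cap\{y_j>0\}|_e-|E\cap Q_i\cap\{y_j<0\}|_e=0$,
\item[{\rm (}$\N_{iii}${\rm )}]
$|E\setminus(Q_1\cup\dots\cup Q_k)|-\beta\omega=0$.
\end{enumerate}
\end{Def}

The left-hand sides are the components of a map
$$
\Psi:\CM\to\R^d,\qquad d=k(n+2)+1,
$$
which is Lipschitz for the $L^1$ distance $|E\triangle E'|$, and
$\N_k=\Psi^{-1}(0)$. Condition ($\N_i$) is the substitute for the Nehari
condition. Indeed, for $h\equiv1$ the energy of a Euclidean ball of radius $r$ is
$\omega e(r)$, and this is largest when the volume equals $\omega$.

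We begin with the cost of the component in ($\N_{iii}$).

\begin{Lem}\label{rest}
For large $c$, every $E\in\CM$ with $|E|\le\beta\omega$ satisfies
$\A(E)\ge|E|$.
\end{Lem}
\begin{proof}
By a theorem of B\'erard and Meyer \cite{BMe}, for each $\delta>0$ all subsets
of $(M,g)$ of sufficiently small volume satisfy the Euclidean isoperimetric
inequality, with the constant multiplied by $1-\delta$. The inequality is scale
invariant, and the original volume of $E$ is at most $\eps^{n+1}\omega$. So, for
large $c$,
$$
P(E)\ge(1-\delta)(n+1)\,\omega^{1/(n+1)}|E|^{n/(n+1)}
\ge(1-\delta)(n+1)\,\beta^{-1/(n+1)}|E|.
$$
By (\ref{beta}), we can choose $\delta$ so that the right-hand side is at least
$(n\max h+1)|E|$.
\end{proof}

The main estimate says that the energy on $\N_k$ exceeds that of $k$ unit balls
by an amount which does not depend on $k$.

\begin{Lem}\label{lower}
If $\gamma$ is small and $c$ is large, then
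$$
E\in\N_k\quad\Rightarrow\quad\A(E)\ge\Big(k+\frac\beta2\Big)\omega.
$$
\end{Lem}
\begin{proof}
By the coarea formula, for each $i=1,\dots,k$ there is $s_i\in(R,2R)$ for which
(\ref{cut}) holds along $\partial Q_i(s_i)$ and
$$
\Hn(E\cap\partial Q_i(s_i))\le\frac2R\,\big|E\cap(Q_i(2R)\setminus Q_i)\big|.
$$
By ($\N_{iii}$), the sum of the right-hand sides is at most $2\beta\omega/R$.
Set $E_i=E\cap Q_i(s_i)$ and $E_0=E\setminus(E_1\cup\dots\cup E_k)$. Since
$R\ge16$,
\begin{equation}\label{split}
\A(E)\ge\sum_{i=0}^k\A(E_i)-\frac{\beta\omega}4.
\end{equation}
We have $|E_0|\le\beta\omega$, so $\A(E_0)\ge|E_0|$ by Lemma~\ref{rest}.

Now let $i\ge1$, and regard $E_i$ as a subset of $\R^{n+1}$. Condition ($\N_i$)
gives $|E_i\cap Q(R)|_e=\omega$. The three conditions together give, for large
$c$,
$$
|E_i\cap\{\pm y_j>0\}|_e\le\frac\omega2+(1+C\eps^2)\beta\omega\le\frac9{10}\,\omega,
$$
because $\beta\le1/3$. Hence $P_e(E_i)\ge(n+1)|E_i|_e$ by Lemma~\ref{euclid}.
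Using (\ref{compare}) and (\ref{h}),
$$
\A(E_i)\ge(1-C\eps^2)(n+1)|E_i|-n(1+C\tau)|E_i|\ge(1-C\tau)|E_i|.
$$
Finally, $|E|=(1+O(\eps^2))k\omega+\beta\omega$. Substituting in (\ref{split}),
$$
\A(E)\ge(1-C\tau)|E|-\frac{\beta\omega}4\ge\Big(k+\frac{3\beta}4\Big)\omega-Ck\tau.
$$
By (\ref{small}), $Ck\tau\le\beta\omega/4$ when $\gamma$ is small.
\end{proof}

The last lemma of this section bounds the energy of a union of balls. It holds
however the balls overlap, and this is what will allow us to let them collide.

\begin{Lem}\label{balls}
For large $c$, any points $x_1,\dots,x_l\in M$ and any radii
$r_1,\dots,r_l\in[0,\rb]$ satisfy
$$
\A\Big(\bigcup_{i=1}^lB(x_i,r_i)\Big)\le\omega\sum_{i=1}^le(r_i)+Cl\eps^2.
$$
\end{Lem}
\begin{proof}
Let $\A^0(E)=P(E)-n|E|$, so that $\A\le\A^0$. Let $B=B(x,r)$ with $r\le\rb$. In
normal coordinates centered at $x$, the vector field
$\rb^{-1}\sum_jy_j\partial_j$ has length at most $1$ on $\bar B$. By (\ref{div})
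and (\ref{rbar}), its divergence is at least $n$ for large $c$. The divergence
theorem then shows that $\A^0\ge0$ on all subsets of $B$. From (\ref{submod}),
for every $E\in\CM$,
$$
\A^0(E\cup B)\le\A^0(E)+\A^0(B)-\A^0(E\cap B)\le\A^0(E)+\A^0(B).
$$
By (\ref{compare}), $\A^0(B)\le\omega e(r)+C\eps^2$. The lemma follows by adding
the balls one at a time.
\end{proof}

\section{Existence of min-max solutions}\label{section3}

Our test family consists of $k$ unlabeled balls with arbitrary centers, and one
more ball centered at $a_0$. Its parameter space is
$$
X=\Big(\big(M\times[0,\rb]\big)^k/S_k\Big)\times[0,\rb],
$$
where the symmetric group $S_k$ permutes the factors. For
$\xi=\big([(x_1,r_1),\dots,(x_k,r_k)],r_0\big)\in X$, we define
$$
\Gamma(\xi)=B(a_0,r_0)\cup\bigcup_{i=1}^kB(x_i,r_i).
$$
Let $Z\subset X$ be the closed set of those $\xi$ for which one of the radii
$r_0,\dots,r_k$ equals $0$ or $\rb$, or two of the centers $x_1,\dots,x_k$
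coincide. The group $S_k$ acts freely on configurations with distinct centers.
So $X\setminus Z$ is a smooth manifold without boundary, possibly nonorientable,
and its dimension is $d=k(n+2)+1$.

\begin{Lem}\label{upper}
If $\gamma$ is small and $c$ is large, then
$$
\sup_X\A\circ\Gamma\le\Big(k+1+\frac\beta4\Big)\omega\qquad\mbox{and}\qquad
\sup_Z\A\circ\Gamma\le\Big(k+\frac\beta4\Big)\omega.
$$
\end{Lem}
\begin{proof}
We apply Lemma~\ref{balls}. By (\ref{small}), the error $C(k+1)\eps^2$ is at most
$\beta\omega/8$ when $\gamma$ is small. The first bound follows from $e\le1$.
Let $\xi\in Z$. If some $r_i$ is $0$ or $\rb$, then $e(r_i)\le\beta/8$. If two
centers coincide, then one of the two balls contains the other, and $\Gamma(\xi)$
is a union of $k$ balls. In both cases we obtain the second bound.
\end{proof}

The min-max theory uses the $\F$-distance on $\CM$. This is the sum of the $L^1$
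distance between two sets and the distance between the varifolds of their
reduced boundaries. The next lemma, proved in the Appendix, says that $\Gamma$
is admissible for that theory.

\begin{Lem}\label{admissible}
The pair $(X,Z)$ is homeomorphic to a pair formed by a cubical subcomplex of
some cube $[0,1]^q$ and one of its subcomplexes. For large $c$, the map
$\Gamma:X\to\CM$ is continuous for the $\F$-distance.
\end{Lem}

We come to the degree argument.

\begin{Prop}\label{link}
Let $\gamma$ be small and $c$ be large. There is $\delta>0$, which may depend on
$c$ and $k$, with the following property. If $\Gamma':X\to\CM$ is continuous in
$L^1$ and $|\Gamma'(\xi)\triangle\Gamma(\xi)|<\delta$ for all $\xi\in Z$, then
$\Gamma'(X)$ meets $\N_k$.
\end{Prop}
\begin{proof}
Let $f:X\to\R^d$ be continuous and without zeros on $Z$. Its zero set is a
compact subset of the $d$-manifold $X\setminus Z$, so $f$ has a degree modulo
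$2$ at the origin, which we denote by $\deg_2f$ (see \cite{Mi}). This degree is
invariant under homotopies without zeros on $Z$, and it vanishes if $f$ has no
zeros. If all the zeros lie in one chart, it is the parity of the Brouwer degree
in that chart.

By Lemmas~\ref{lower} and \ref{upper}, $\Psi\circ\Gamma$ has no zeros on $Z$. We
claim that
\begin{equation}\label{degree}
\deg_2(\Psi\circ\Gamma)=1.
\end{equation}

Suppose $\Gamma(\xi)\in\N_k$. By ($\N_i$), each of the $k$ cubes $Q_i$ meets one
of the balls which form $\Gamma(\xi)$. The ball centered at $a_0$ meets no cube,
and no ball meets two cubes. So we can label the other $k$ balls in such a way
that $B(x_i,r_i)$ is the only one which meets $Q_i$. By ($\N_i$) and
($\N_{ii}$), this ball has points on both sides of each hyperplane $\{y_j=0\}$.
Since $r_i\le3/2$, it follows that $x_i\in Q_i(2)$. Therefore all the zeros of
$\Psi\circ\Gamma$ lie in the interior of the box
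$$
D=\prod_{i=1}^k\Big(\overline{Q_i(3)}\times[0,\rb]\Big)\times[0,\rb].
$$
The cubes are disjoint, so $D$ embeds in $X$, and its interior is a chart of
$X\setminus Z$. We use as coordinates the numbers $y_j(x_i)$, $r_i$ and $r_0$.

For $\xi\in D$ and $i\ge1$, the ball $B(x_i,r_i)$ is contained in $Q_i$, and the
part of $\Gamma(\xi)$ outside the cubes is $B(a_0,r_0)$. We pair the components
of $\Psi\circ\Gamma$ with the coordinates of $D$, and look at their signs on
opposite faces.
\begin{itemize}
\item The component ($\N_i$) with index $i$ is negative when $r_i=0$. It is
positive when $r_i=\rb$, by (\ref{compare}) and $\rb>1$.
\item The component ($\N_{ii}$) with indices $i,j$ is nonpositive when
$y_j(x_i)=-3$ and nonnegative when $y_j(x_i)=3$. In each case the ball lies on
one side of $\{y_j=0\}$.
\item The component ($\N_{iii}$) is negative when $r_0=0$ and positive when
$r_0=\rb$.
\end{itemize}
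Let $\xi_*$ be the center of $D$, and order the components according to this
pairing. The signs show that, for $0<t\le1$, the map
$$
\xi\longmapsto(1-t)\,\Psi(\Gamma(\xi))+t\,(\xi-\xi_*)
$$
has no zeros on $\partial D$. We already know that it has none for $t=0$. So the
Brouwer degree of $\Psi\circ\Gamma$ in $D$ is $1$, which proves (\ref{degree}).

Since $Z$ is compact, $\min_Z|\Psi\circ\Gamma|>0$. As $\Psi$ is Lipschitz, we can
choose $\delta$ so that the hypothesis on $\Gamma'$ implies
$|\Psi\circ\Gamma'-\Psi\circ\Gamma|<|\Psi\circ\Gamma|$ on $Z$. The linear
homotopy between the two maps then gives $\deg_2(\Psi\circ\Gamma')=1$. Thus
$\Psi\circ\Gamma'$ has a zero.
\end{proof}

We now state the min-max theorem on which we rely. It originates in the work of
Zhou and Zhu \cite{ZZ1}, \cite{ZZ2}. The version with several parameters and a
subcomplex $Z$ is \cite[Theorem~1.7]{Z1}, which covers case (b). For constant
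mean curvature, see \cite{D}.

\begin{Thm}[Zhou--Zhu, Zhou, Dey]\label{minmax}
Let $M$ be a closed Riemannian manifold of dimension $n+1$, with $2\le n\le6$,
let $c>0$, and let $h$ be as in {\rm (a)} or {\rm (b)}. Let $X$ be a cubical
subcomplex of a cube, $Z$ a subcomplex of $X$, and $\Gamma:X\to\CM$ an
$\F$-continuous map. Denote by $\Pi$ the set of sequences $(\Gamma_\ell)$ of
$\F$-continuous maps from $X$ to $\CM$ for which there are $L^1$-continuous
homotopies $\Theta_\ell:[0,1]\times X\to\CM$, from $\Gamma_\ell$ to $\Gamma$,
with
$$
\lim_{\ell\to\infty}\ \sup_{t\in[0,1],\ \xi\in Z}
\F\big(\Theta_\ell(t,\xi),\Gamma(\xi)\big)=0.
$$
Set
$$
L=\inf_{(\Gamma_\ell)\in\Pi}\ \limsup_{\ell\to\infty}\ \sup_X\A_c\circ\Gamma_\ell.
$$
If $L>\max\{\sup_Z\A_c\circ\Gamma,\,0\}$, then {\rm (\ref{eq})} has a solution
$\Omega$ with $\A_c(\Omega)=L$.
\end{Thm}

\begin{proof}[\bf Proof of Theorem~\ref{thm}]
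Fix $\gamma$ and $c_0$ so that all the preceding statements hold for $c>c_0$ and
$1\le k\le\gamma c^\alpha$, and so that $\gamma c_0^\alpha\ge1$. By
Lemma~\ref{admissible}, we can form the class $\Pi$ of our family $\Gamma$. Let
$L_k$ be its min-max value for $\A_c=\eps^n\A$.

The constant sequence $\Gamma_\ell=\Gamma$ belongs to $\Pi$, so Lemma~\ref{upper}
bounds $L_k$ from above. If $(\Gamma_\ell)\in\Pi$, then $\Gamma_\ell\to\Gamma$ in
$L^1$, uniformly on $Z$. By Proposition~\ref{link}, $\Gamma_\ell(X)$ meets $\N_k$
for large $\ell$, so Lemma~\ref{lower} bounds $L_k$ from below. We obtain
\begin{equation}\label{window}
\sup_Z\A_c\circ\Gamma\le\Big(k+\frac\beta4\Big)m_c<\Big(k+\frac\beta2\Big)m_c
\le L_k\le\Big(k+1+\frac\beta4\Big)m_c.
\end{equation}
Theorem~\ref{minmax} gives a solution $\Omega_k$ with $\A_c(\Omega_k)=L_k$, and
(\ref{levels}) holds. By (\ref{window}), $L_k$ is strictly increasing in $k$.
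Hence the sets $\Omega_k$ are distinct elements of $\CM$.

A solution is determined by its boundary. Indeed, since $c\,h>0$, the mean
curvature vector of the boundary determines the outer normal almost everywhere.
So the characteristic functions of two solutions with the same boundary have the
same distributional gradient, and they differ by a constant. Neither set is null
or of full measure, so the constant is zero. It follows that the hypersurfaces
$\partial\Omega_k$ are pairwise distinct.

Each $\partial\Omega_k$ is the image of an immersed closed manifold. The image
of each component of that manifold is a connected, closed, almost embedded
hypersurface of mean curvature $c\,h$. If $M$ contains only $K$ such
hypersurfaces, then they have at most $2^K$ different unions. Therefore
$2^K\ge\lfloor\gamma c^\alpha\rfloor$.
\end{proof}

\section{Appendix}

Here we supply the proofs of Lemmas~\ref{euclid} and \ref{admissible}.

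\begin{proof}[\bf Proof of Lemma~\ref{euclid}]
Define $\delta>0$ by
$$
(n+1)\,\omega^{1/(n+1)}-2\delta=(n+1)\big({\textstyle\frac9{10}}\,\omega\big)^{1/(n+1)},
$$
and take $R\ge16$ with $\delta R>(n+1)\,\omega^{1/(n+1)}$. The function
$\mu(s)=|E\cap\{y_1>s\}|_e$ is Lipschitz and nonincreasing, and
$-\mu'(s)=\Hn(E\cap\{y_1=s\})$ for almost every $s$. We claim that
\begin{equation}\label{ode}
-\mu'(s)\le\delta\,\mu(s)^{n/(n+1)}
\end{equation}
on a subset of $(0,R)$ of positive measure. Otherwise $\mu$ is strictly
decreasing, hence positive, on $[0,R)$, and
$(\mu^{1/(n+1)})'<-\delta/(n+1)$ almost everywhere there. This gives
$\mu(0)^{1/(n+1)}\ge\delta R/(n+1)>\omega^{1/(n+1)}$, against the hypothesis.

Choose $s\in(0,R)$ for which (\ref{ode}) and (\ref{cut}) hold, and let
$E'=E\cap\{y_1<s\}$. We apply (\ref{iso}) to $E\setminus E'$, whose volume is
$\mu(s)\le\frac9{10}\omega$, and get
\begin{eqnarray*}
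P_e(E)&\ge&P_e(E')+\Big((n+1)\,\omega^{1/(n+1)}-2\delta\Big)\mu(s)^{n/(n+1)}\\
&\ge&P_e(E')+(n+1)\,|E\setminus E'|_e.
\end{eqnarray*}
The hypotheses of the lemma pass to subsets. So we can repeat this step on $E'$
with $-y_1$ in place of $y_1$, then with $y_2$, $-y_2$, and so on. After $2(n+1)$
steps we reach a set $E''\subset E\cap Q(R)$ with
$$
P_e(E)\ge P_e(E'')+(n+1)\,|E\setminus E''|_e.
$$
As $|E''|_e\le\omega$, inequality (\ref{iso}) gives $P_e(E'')\ge(n+1)|E''|_e$, and
the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{admissible}]
Triangulate $M$ and order the vertices. The associated product triangulation of
$M^k$ is invariant under $S_k$, and the sets $\{x_i=x_j\}$ are subcomplexes. Take
its product with the cube $[0,\rb]^{k+1}$, regarded as the cell complex of its
faces, and subdivide barycentrically. We obtain a simplicial complex on which
$S_k$ acts simplicially, and in which the preimage of $Z$ is an invariant
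subcomplex. After two more barycentric subdivisions, the quotient $(X,Z)$ is a
finite simplicial pair \cite[Chapter~III, \S1]{B}. Every finite simplicial
complex is homeomorphic to a cubical subcomplex of a cube, in a way which takes
subcomplexes to subcomplexes \cite[Chapter~4]{BP}. This proves the first
assertion.

For the second, consider balls $B_i^\ell$, $i=0,\dots,k$, whose centers and radii
converge as $\ell\to\infty$ to those of balls $B_i$. Let
$E_\ell=\bigcup_iB_i^\ell$ and $E=\bigcup_iB_i$. Then $E_\ell\to E$ in $L^1$. By
the lower semicontinuity of the perimeter and Reshetnyak's continuity theorem
\cite[Theorem~2.39]{AFP}, convergence in the $\F$-distance will follow from
\begin{equation}\label{limsup}
\limsup_{\ell\to\infty}P(E_\ell)\le P(E).
\end{equation}
By (\ref{submod}), we may discard the balls whose radii tend to zero. The
remaining spheres $\Sigma_i^\ell=\partial B_i^\ell$ converge smoothly to
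$\Sigma_i=\partial B_i$.

Suppose that two distinct spheres $\Sigma_i$ and $\Sigma_j$ are tangent at a
point $p$. Then their centers are distinct, and both lie on the geodesic through
$p$ normal to the spheres. For large $c$ only one short geodesic passes through
the two centers, so there are at most two such points $p$. At all other common
points the spheres are transversal. Hence the set $T$ of points which lie on two
distinct spheres is compact and $\Hn$-null.

Given $\delta>0$, choose an open set $U\supset T$ with
$\sum_i\Hn(\bar U\cap\Sigma_i)<\delta$. The set $\partial E\setminus U$ is a
disjoint union of compact pieces of spheres. So there is a smooth vector field
$W$ on $M$, with $|W|\le1$, which agrees with the outer unit normal of $B_i$ on
$(\Sigma_i\cap\partial E)\setminus U$, for every $i$.

Almost every point of the reduced boundary $\partial^*E_\ell$ lies on some
$\Sigma_i^\ell$, and there the outer normal $\nu_\ell$ of $E_\ell$ is that of
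$B_i^\ell$. Any limit of points of $(\Sigma_i^\ell\cap\partial E_\ell)\setminus U$
belongs to $(\Sigma_i\cap\partial E)\setminus U$. Consequently
$W\cdot\nu_\ell\ge1-o(1)$ almost everywhere on $\partial^*E_\ell\setminus U$,
uniformly. Also, $\Hn(\partial^*E_\ell\cap U)<\delta$ for large $\ell$. By the
divergence theorem,
$$
P(E_\ell)\le\int_{E_\ell}\dv W+2\delta+o(1)=\int_E\dv W+2\delta+o(1)
\le P(E)+2\delta+o(1).
$$
Since $\delta$ is arbitrary, (\ref{limsup}) holds.
\end{proof}

\end{document}
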